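\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\PS}{\mathrm{PS}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
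\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Homotopy invariance of motivic spectra]
{Homotopy invariance of motivic spectra\\ away from the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over a regular noetherian scheme of characteristic~0 the sphere
spectrum and the algebraic cobordism spectrum of Annala, Hoyois and Iwasa are
homotopy invariant, and therefore agree with those of Morel and Voevodsky.
Over any regular noetherian scheme this holds once the residue characteristics
are inverted. The main step is that, over an arbitrary base, every motivic
spectrum is homotopy invariant modulo an invertible integer. For $K$-theory
this is a theorem of Weibel.
\end{abstract}

\subjclass[2020]{14F42, 19E08, 19D35}
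\keywords{Motivic spectrum, algebraic cobordism, homotopy invariance, dilation}

\maketitle
\tableofcontents

\section*{Introduction}

Let $S$ be a quasi-compact and quasi-separated scheme. The stable homotopy
category $\SH(S)$ of Morel and Voevodsky is built from Nisnevich sheaves on
smooth $S$-schemes by making $\bP^1$ invertible and $\A^1$ contractible.
Annala, Hoyois and Iwasa \cite{AI,AHI1,AHI2} replaced the second requirement by
excision for smooth blow-ups. Their category $\MS(S)$ of \emph{motivic spectra}
has room for Hodge cohomology and for the $K$-theory of singular schemes, and it
contains $\SH(S)$ as the full subcategory of homotopy invariant objects. It has
its own sphere spectrum $\one$ and cobordism spectrum $\MGL$, and the reflection
$L$ onto $\SH(S)$ turns these into the classical ones. When $S$ is regular,
$K$-theory is homotopy invariant, and a basic problem left open by the
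construction is whether the maps
\begin{equation}\label{intro-maps}
\one\longrightarrow L\one,\qquad \MGL\longrightarrow L\MGL
\end{equation}
are equivalences as well. In other words, does the new theory have the same
stable stems, and the same cobordism groups of smooth varieties, as the old one?

With rational coefficients, $\MGL$ and the plus part of $\one$ have been
expressed in terms of $K$-theory in \cite{AHI2} and \cite{Ho}, which answers the
question for them. We know of no earlier answer with integral or finite
coefficients, even over $\mathbb{C}$. The following result
(Theorem \ref{MainTheorem} below) settles the problem in characteristic~0.

\begin{thm}\label{Main-intro}
Let $S$ be a regular noetherian scheme. If $S$ is a $\Q$-scheme then the maps
\eqref{intro-maps} are equivalences. In general they become equivalences when
the positive residue characteristics of $S$ are inverted.
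\end{thm}

The same holds for all colimits of dualizable objects. Over a field of
characteristic~0 these turn out to be exactly the homotopy invariant motivic
spectra (Corollary \ref{cor:field}). We deduce Theorem \ref{Main-intro} from the
following statement (\ref{thm:finite} and \ref{cor:complete} below), in which
neither the base nor the spectrum is restricted.

\begin{thm}\label{finite-intro}
If the integer $c$ is invertible on $S$, then $E/c$ is homotopy invariant for
every $E$ in $\MS(S)$. For every prime $\ell$ invertible on $S$, the functor $L$
induces an equivalence
\[
\MS(S)^\wedge_\ell\simeq\SH(S)^\wedge_\ell.
\]
\end{thm}

If no residue field of $S$ is $\F_2$, we do not even need excision for blow-ups.
Thus inverting $\bP^1$ on Nisnevich sheaves of spectra already contracts the
affine line $\ell$-adically.

For $K$-theory, the first assertion of Theorem \ref{finite-intro} is due to
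Weibel \cite{We}. Tabuada \cite{Ta} extended it to dg categories, and Binda,
Cao, Kai and Sugiyama \cite{BCKS} proved an analogue for reciprocity sheaves.
Those arguments depend on Witt vector actions or on transfers with a modulus
condition, and no such structure is given in our situation.

Our approach has a parallel in the work of Corti\~nas, Haesemeyer, Walker and Weibel
\cite{CHWW} on Gubeladze's nilpotence conjecture \cite{Gu}. They remove the
obstruction to homotopy invariance on a toric variety by iterating its
\emph{dilations} $\theta_c$, the maps which raise toric coordinates to the
$c$-th power. To control $\theta_c$, they factor it through a $c$-fold
subdivision on which the cyclic group of order $c$ acts \cite[Section 3]{CHWW},
and they assemble the local results by descent. We work with the toric
variety $\bP^1$ with its two fixed points. The edgewise subdivision of
\cite{CHWW} loosely resembles our decomposition of $\theta_c^{-1}(1)$ into $c$
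points, and topological cyclic homology plays no part. We find that, modulo $c$,
all paths from $0$ to $\infty$ become equal after one dilation. After a second
dilation the path can be moved off the point $1$, and so it lies in an affine
line.

Two obstacles have to be dealt with. The usual computations with self-maps of
$\bP^1$ use $\A^1$-homotopies. In their place we use the fact that commutators
act trivially on an invertible object, which is familiar from Voevodsky's cyclic
permutation condition \cite{Vo}. Also, the decomposition requires roots of unity.
We remove them by extending a class over $\bP^1$ and comparing two of its fibers.
This device goes back to Horrocks and Quillen \cite{Qu2}, and for $K$-theory the
resulting descent statement is contained in \cite{vdK}.

We do not settle the problem at a residue characteristic $p$.
Theorem \ref{finite-intro} is false for $c=p$ (Example \ref{ex:hodge}), so a
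proof there would have to use regularity with finite coefficients.

The paper is arranged as follows. Section \ref{sec:spectra} fixes notation for
the categories involved. In Section \ref{sec:line} we introduce paths on $\bP^1$
and reduce homotopy invariance to a statement about them. That statement is
proved in Section \ref{sec:dilations}, in the presence of roots of unity, and
Section \ref{sec:descent} shows that roots of unity may be adjoined.
Section \ref{sec:finite} contains the proof of Theorem \ref{finite-intro}.
In Section \ref{sec:main} we prove Theorem \ref{Main-intro}, and we end by
extending the Dilation theorem of \cite{CHWW}, in characteristic~0, to algebraic
cobordism and stable cohomotopy.

\section{Motivic spectra}\label{sec:spectra}

All schemes are quasi-compact and quasi-separated, and $\Sm_S$ is the category of
smooth $S$-schemes of finite presentation. Products of $S$-schemes are taken over
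$S$. Let $\Shv(S)$ be the $\infty$-category of Nisnevich sheaves of spectra on
$\Sm_S$. We write $M(X)$ for the suspension spectrum of $X_+$. The functor $M$ is
symmetric monoidal, it sends $\emptyset$ to $0$, and it sends Nisnevich squares
to pushouts. Let $\tM(X)$ be the fiber of the map
$\epsilon:M(X)\to M(S)=\one$, and put
\[
T=\tM(\bP^1),\qquad N=\tM(\A^1).
\]

\begin{defn}\label{def:cats}
Let $\PS(S)$ be the presentably symmetric monoidal $\infty$-category obtained
from $\Shv(S)$ by inverting $T$ for the tensor product \cite{Ro}. Let $\MS(S)$ be
the symmetric monoidal localization of $\PS(S)$ in which $M$ sends the blow-up
square of a smooth scheme along a smooth closed subscheme to a pushout. We keep
the notation $M(X)$, $T$, $N$ in both categories. An object $E$ of either one is
\emph{homotopy invariant} if the internal mapping object $\uHom(N,E)$ is zero.
\end{defn}

This $\MS(S)$ is the category of \cite{AHI2}; the Zariski version considered in
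\cite{AHI1} maps to it. By its universal property \cite{Ro}, $\SH(S)$ is the
quotient of $\PS(S)$ by the localizing tensor ideal generated by $N$. Since
smooth blow-up squares are pushouts in $\SH(S)$ \cite{MV}, it is also the
corresponding quotient of $\MS(S)$. In both cases the right adjoint of the
quotient functor $L$ identifies $\SH(S)$ with the full subcategory of homotopy
invariant objects.

\medskip
\noindent\textbf{Convention.} In Sections \ref{sec:spectra}--\ref{sec:finite},
$\cC(S)$ stands for either $\MS(S)$ or $\PS(S)$. In the second case we assume
that no residue field of $S$ is $\F_2$, a condition inherited by all $S$-schemes.
Equalities of morphisms are meant in the homotopy category. We write
$f\equiv g\pmod c$ if $f-g=ch$ for some morphism $h$, and $E/c$ is the cofiber of
multiplication by $c$ on $E$.
\medskip

A morphism $f:S'\to S$ induces a symmetric monoidal functor
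$f^*:\cC(S)\to\cC(S')$ with $f^*M(X)=M(X\times S')$ and with a right adjoint
$f_*$. If $S'$ is in $\Sm_S$ then $f^*$ also has a left adjoint $f_\sharp$
satisfying the projection formula. Indeed, on sheaves $(f_\sharp,f^*)$ is an
adjunction of $\Shv(S)$-modules, both functors preserve smooth blow-up squares,
and such an adjunction persists after extension of scalars. In this case
\begin{equation}\label{eq:smooth}
E\otimes M(S')\simeq f_\sharp f^*E,\qquad
\uHom(N\otimes M(S'),E)\simeq f_*\uHom(N,f^*E).
\end{equation}

\begin{lem}\label{lem:local}
Let $S$ be a finite union of quasi-compact open subschemes $S_j$. If the
restriction of $E\in\cC(S)$ to each $S_j$ is zero (resp., homotopy invariant),
then $E$ is zero (resp., homotopy invariant).
\end{lem}

\begin{proof}
By Mayer-Vietoris, $\one$ is a finite colimit of objects $M(V)$, where each $V$
is open in some $S_j$. By \eqref{eq:smooth} the objects $E\otimes M(V)$ (resp.,
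$\uHom(N\otimes M(V),E)$) vanish.
\end{proof}

For a morphism $Y\to X$ in $\Sm_S$, let $M(X/Y)$ be the cofiber of
$M(Y)\to M(X)$. It is also the cofiber of $\tM(Y)\to\tM(X)$.

\begin{lem}\label{lem:disjoint}
Let $Z_1,\dots,Z_n$ be pairwise disjoint closed subsets of $X\in\Sm_S$ with
quasi-compact complements, and let $Z$ be their union. Then the natural map
\[
M(X/X-Z)\longrightarrow\bigoplus\nolimits_j M(X/X-Z_j)
\]
is an equivalence.
\end{lem}

\begin{proof}
By induction we may take $n=2$. The open sets $X-Z_1$ and $X-Z_2$ cover $X$, so
$M$ takes their Mayer-Vietoris square to a pushout. Map this square to the
constant square $M(X)$ and take cofibers. The result is a pushout, hence a
pullback, with initial vertex $M(X/X-Z)$ and final vertex $M(X/X)=0$.
\end{proof}

\section{The projective line}\label{sec:line}

We write $y$ for the coordinate on $\bP^1$. A section $a$ of $X\in\Sm_S$ defines
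a map $[a]:\one\to M(X)$ which splits $\epsilon$. Hence $\tM(X)$ is a summand of
$M(X)$, and for two sections $a,b$ we may regard $[a]-[b]$ as a map
$\one\to\tM(X)$.

\subsection{Automorphisms}

\begin{lem}\label{lem:commutator}
The following automorphisms of $\bP^1_S$ induce the identity of $T$:
\begin{enumerate}
\item $y\mapsto\omega^2y$, for any unit $\omega$ on $S$;
\item $y\mapsto y+1$, provided there is a unit $u$ on $S$ such that $u-1$ is a
unit.
\end{enumerate}
\end{lem}

\begin{proof}
Since $T$ is invertible, its endomorphism ring is isomorphic to that of $\one$,
which is commutative. Hence every commutator $ghg^{-1}h^{-1}$ of automorphisms of
$\bP^1_S$ acts as the identity on $T=\tM(\bP^1)$. For (1) take $g(y)=\omega y$
and $h(y)=1/y$. For (2) take $g(y)=uy$ and $h(y)=y+(u-1)^{-1}$.
\end{proof}

\begin{defn}
We call $S$ \emph{good} if $[0]=[\infty]$ as maps $\one\to M(\bP^1)$ in $\cC(S)$.
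\end{defn}

A scheme over a good scheme is good. The automorphisms of $\bP^1_\Z$ realize all
permutations of $0,1,\infty$, so $S$ is good if and only if $[0]=[1]$.

\begin{lem}\label{lem:good}
The scheme $S$ is a finite union of good quasi-compact open subschemes.
\end{lem}

\begin{proof}
In $\MS(S)$ the equality $[0]=[1]$ always holds; it is a case of the
$\bP$-homotopy invariance theorem \cite[Theorem 4.1]{AHI1}. For $\PS(S)$, our
assumption on residue fields shows that Zariski locally there is a function $u$
such that $u$ and $u-1$ are units. Then Lemma \ref{lem:commutator}(2), applied to
$[0]-[\infty]:\one\to T$, gives $[1]-[\infty]=[0]-[\infty]$.
\end{proof}

\subsection{Paths}
For the rest of this section $S$ is good. Put
\[
U=\bP^1-\{1\},\qquad J=M(\bP^1/\{0,\infty\}),\qquad Q=M(\bP^1/U).
\]
We identify $\tM(\{0,\infty\})$ with $\one$ by means of $[0]-[\infty]$. The
inclusion $\{0,\infty\}\subset U$ gives a map of cofiber sequences
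\begin{equation}\label{eq:ladder}
\begin{array}{ccccccc}
\one&\xrightarrow{\ 0\ }&T&\xrightarrow{\ i\ }&J&\xrightarrow{\ \partial\ }&\one[1]\\[3pt]
\big\downarrow{\scriptstyle e}&&\big\|&&\big\downarrow{\scriptstyle q}&&
\big\downarrow{\scriptstyle e[1]}\\[3pt]
\tM(U)&\longrightarrow&T&\xrightarrow{\ qi\ }&Q&\xrightarrow{\ \delta\ }&\tM(U)[1],
\end{array}
\end{equation}
where $e=[0]-[\infty]$. The first map of the top row is zero because $S$ is good.

\begin{lem}\label{lem:split}
The map $qi:T\to Q$ has a left inverse.
\end{lem}

\begin{proof}
We must show that $\tM(U)\to T$ is zero. An automorphism of $\bP^1$ carries $U$
to $\A^1$, so we may consider $N\to T$ instead. Let
$\A^1\times\bP^1\to\bP^1$ be the action by translations. Its restriction to
$\A^1\times\{0\}$ is the inclusion, and its restriction to
$\A^1\times\{\infty\}$ is constant. As $[0]=[\infty]$, the map
$M(\A^1)\to M(\bP^1)$ induced by the inclusion equals $[\infty]\epsilon$, which
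vanishes on $N$.
\end{proof}

\begin{defn}
A \emph{path} is a map $\gamma:\one[1]\to J$ such that $\partial\gamma=\id$.
\end{defn}

By the top row of \eqref{eq:ladder}, paths exist, and the difference of two paths
has the form $ia$ with $a:\one[1]\to T$. An endomorphism $g$ of $\bP^1$ fixing
the sections $0$ and $\infty$ acts on that row, by the identity on $\one$. We
write $g$ for its action on $T$ and on $J$. Thus $gi=ig$, and $g\gamma$ is a path
whenever $\gamma$ is.

\begin{prop}\label{prop:criterion}
If there is a path $\gamma$ with $q\gamma\equiv0\pmod c$, then $N/c=0$.
\end{prop}

\begin{proof}
By \eqref{eq:ladder} we have $\delta q\gamma=e[1]\,\partial\gamma=e[1]$, so
$e\equiv0\pmod c$. The function $1/(1-y)$ is an isomorphism $U\cong\A^1$ which
sends $0$ to $1$ and $\infty$ to $0$. Therefore $[1]\equiv[0]\pmod c$ as maps
$\one\to M(\A^1)$. Tensor these maps with $M(\A^1)$ and compose with the map
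induced by the multiplication $\A^1\times\A^1\to\A^1$. We obtain
$\id\equiv[0]\epsilon\pmod c$ as endomorphisms of $M(\A^1)$. On the summand $N$
this says that $\id_N=ch$ for some $h$. Hence multiplication by $c$ is an
automorphism of $N$.
\end{proof}

\section{Dilations}\label{sec:dilations}

Fix an integer $c\ge2$. The dilation $\theta_c$ of the toric scheme $\bP^1$ is
the map $y\mapsto y^c$. It fixes $0$ and $\infty$, so it acts on $T$, on $J$ and
on paths.

Let $\Phi_n$ be the $n$-th cyclotomic polynomial. Throughout this section $S$ is
a good scheme over $\Z[1/c][x]/\Phi_{c^2}(x)$. The element $x^c$ generates a
cyclic group $\mu$ of order $c$ in the units of this ring. We have
$y^c-1=\prod_{\zeta\in\mu}(y-\zeta)$, and the sections $\zeta\in\mu$ of $\bP^1$
are pairwise disjoint because $c$ is invertible. Every $\zeta\in\mu$ is the
$c$-th power of a unit. It is also the square of a unit: if $c$ is even this
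follows from the previous sentence, and if $c$ is odd then squaring is a
bijection of $\mu$. For a unit $\omega$, we write $\omega$ for the automorphism
$y\mapsto\omega y$ of $\bP^1$.

The following formula loosely resembles the factorization of $\theta_c$
through the edgewise subdivision in \cite[Section 3]{CHWW}.

\begin{prop}\label{prop:subdivision}
There is an endomorphism $\vartheta$ of $Q$ such that
\[
q\,\theta_c=\sum_{\zeta\in\mu}\vartheta\,q\,\zeta\ :\ J\longrightarrow Q.
\]
\end{prop}

\begin{proof}
Put $Q_\mu=M(\bP^1/\bP^1-\mu)$ and $Q_\zeta=M(\bP^1/\bP^1-\{\zeta\})$, so that
$Q_1=Q$. Let $q_\mu:J\to Q_\mu$ and $q_\zeta:J\to Q_\zeta$ be the natural maps.
By Lemma \ref{lem:disjoint}, the natural maps $Q_\mu\to Q_\zeta$ are the
projections of a direct sum decomposition. Let $s_\zeta:Q_\zeta\to Q_\mu$ be the
corresponding inclusions. Then $q_\mu=\sum s_\zeta q_\zeta$.

The automorphism $\zeta^{-1}$ of $\bP^1$ preserves $\bP^1-\mu$. It acts on
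$Q_\mu$ compatibly with the projections, so it permutes the summands, carrying
$Q_\zeta$ to $Q_1$. Thus
\[
\zeta^{-1}s_\zeta=s_1\zeta^{-1}\qquad\text{and}\qquad
\zeta^{-1}q_\zeta=q\,\zeta^{-1}.
\]
Since $\theta_c^{-1}(U)=\bP^1-\mu$, the dilation induces a map
$\bar\theta:Q_\mu\to Q$ with $q\theta_c=\bar\theta q_\mu$. We have
$\bar\theta\zeta^{-1}=\bar\theta$, because $\theta_c\zeta^{-1}=\theta_c$ as
morphisms of schemes. Therefore
\[
q\,\theta_c=\sum_\zeta\bar\theta\,s_\zeta q_\zeta
=\sum_\zeta\bar\theta\,\zeta^{-1}s_\zeta q_\zeta
=\sum_\zeta\bar\theta\,s_1\,q\,\zeta^{-1},
\]
and we may take $\vartheta=\bar\theta s_1$.
\end{proof}

\begin{thm}\label{thm:nilpotence}
The endomorphism $\theta_c$ of $T$ is divisible by $c$. Consequently
$\theta_c\gamma\equiv\theta_c\gamma'\pmod c$ for any two paths $\gamma$ and
$\gamma'$.
\end{thm}

\begin{proof}
Let $r$ be a left inverse of $qi$ (Lemma \ref{lem:split}). Each $\zeta\in\mu$ is
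a square, so it acts as the identity on $T$ by Lemma \ref{lem:commutator}(1).
Proposition \ref{prop:subdivision} now gives
\[
\theta_c=r\,q\,i\,\theta_c=r\,q\,\theta_c\,i
=\sum_\zeta r\,\vartheta\,q\,i\,\zeta=c\cdot r\,\vartheta\,q\,i
\]
as endomorphisms of $T$. If $\gamma-\gamma'=ia$, then
$\theta_c\gamma-\theta_c\gamma'=i\,\theta_c\,a$ is divisible by $c$.
\end{proof}

In particular $\theta_c$ acts nilpotently on $T/c$. In the language of
\cite{CHWW}, the projective line becomes contractible modulo $c$ when the
sequence of dilations $(c,c,\dots)$ is inverted. Two steps of this sequence are
enough for our purpose.

\begin{cor}\label{cor:cyclotomic}
For every path $\gamma$ we have $q\,\theta_c\theta_c\gamma\equiv0\pmod c$. Hence
$N/c=0$ in $\cC(S)$.
\end{cor}

\begin{proof}
Given $\zeta\in\mu$, choose a unit $\omega$ with $\omega^c=\zeta$. Then
$\zeta\theta_c=\theta_c\omega$ as endomorphisms of $\bP^1$. Applying
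Theorem \ref{thm:nilpotence} to the paths $\omega\gamma$ and $\gamma$, we get
\[
\zeta\theta_c\gamma=\theta_c\omega\gamma\equiv\theta_c\gamma\pmod c.
\]
By Proposition \ref{prop:subdivision},
\[
q\,\theta_c\theta_c\gamma=\sum_{\zeta\in\mu}\vartheta\,q\,\zeta\theta_c\gamma
\equiv c\cdot\vartheta\,q\,\theta_c\gamma\equiv0\pmod c.
\]
Since $\theta_c\theta_c\gamma$ is a path, Proposition \ref{prop:criterion}
applies.
\end{proof}

\section{Descent along cyclotomic covers}\label{sec:descent}

In this section we remove the roots of unity. This is the one place where our
argument needs a Nisnevich square that is not a Zariski square.

\begin{prop}\label{prop:retract}
Let $S$ be good, and let $f\in\cO(S)[y]$ be a monic polynomial of positive degree
such that $f(0)$ is a unit and the zero scheme $D\subset\A^1$ of $f$ is \'etale
over $S$. Then $N$ is a retract of $N\otimes M(D)$.
\end{prop}

\begin{proof}
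Let $E$ be the cofiber of $\id\otimes\epsilon:N\otimes M(D)\to N$. It is enough
to show that $N\to E$ is zero. Let $\xi:M(\A^1)\to E$ be the composition of this
map with the projection $M(\A^1)\to N$ defined by the zero section. Then
$\xi\circ[0]=0$, and $\xi$ vanishes on $M(\A^1\times D)$. We will show that
$\xi=0$.

Since $D$ is finite over $S$, it is closed in $\bP^1$. The function
$\phi=f(0)/f(y)$ is regular on $V=\bP^1-D$, with $\phi(0)=1$ and
$\phi(\infty)=0$. Let $\eta:M(\A^1\times V)\to E$ be the pullback of $\xi$ along
\[
g:\A^1\times V\longrightarrow\A^1,\qquad (t,y)\longmapsto t\,\phi(y).
\]
We claim that $\eta$ extends to $M(\A^1\times\bP^1)$.

The diagonal $\Delta$ is open and closed in $D\times D$. Let $W$ be the
complement of $(D\times D)-\Delta$ in $\bP^1\times D$. The projection
$W\to\bP^1$ is \'etale, it is an isomorphism over $D$, and the inverse image of
$V$ is $V\times D$. So we have a Nisnevich square, and $M(\A^1\times\bP^1)$ is
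the pushout of
\[
M(\A^1\times V)\longleftarrow M(\A^1\times V\times D)
\longrightarrow M(\A^1\times W).
\]
The restriction of $\eta$ to the middle term is zero, because it is the pullback
along $g\times\id_D$ of the restriction of $\xi$ to $\A^1\times D$. Hence $\eta$
and the zero map on $M(\A^1\times W)$ are restrictions of a map
$\bar\eta:M(\A^1\times\bP^1)\to E$. This proves the claim.

The restriction of $\bar\eta$ to $\A^1\times\{0\}$ is $\xi$, and its restriction
to $\A^1\times\{\infty\}$ is $\xi\circ[0]\circ\epsilon=0$. These two restrictions
are equal because $S$ is good.
\end{proof}

\begin{cor}\label{cor:descent}
Let $n\ge2$ be invertible on $S$, and let $S_n\subset\A^1_S$ be the zero scheme
of $\Phi_n$.
\begin{enumerate}
\item If $N/c=0$ in $\cC(S_n)$, then $N/c=0$ in $\cC(S)$.
\item If the pullback of $E\in\cC(S)$ to $S_n$ is homotopy invariant, then so is
$E$.
\end{enumerate}
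\end{cor}

\begin{proof}
The hypotheses pass to open subschemes of $S$, so by Lemmas \ref{lem:local} and
\ref{lem:good} we may assume that $S$ is good. We have $\Phi_n(0)=1$, and $S_n$
is \'etale over $S$. By Proposition \ref{prop:retract}, $N/c$ is a retract of
$(N/c)\otimes M(S_n)$, and $\uHom(N,E)$ is a retract of
$\uHom(N\otimes M(S_n),E)$. Now use \eqref{eq:smooth}.
\end{proof}

\section{Homotopy invariance with finite coefficients}\label{sec:finite}

\begin{thm}\label{thm:finite}
Let $c\ge2$ be invertible on $S$. Then multiplication by $c$ is an automorphism
of $N=\tM(\A^1)$ in $\cC(S)$, and $E/c$ is homotopy invariant for every $E$ in
$\cC(S)$.
\end{thm}

\begin{proof}
To prove that $N/c=0$ we may assume that $S$ is good, by Lemmas \ref{lem:local}
and \ref{lem:good}. Then $S_{c^2}$ is a good scheme over
$\Z[1/c][x]/\Phi_{c^2}(x)$, so $N/c$ vanishes over $S_{c^2}$ by
Corollary \ref{cor:cyclotomic}, and over $S$ by Corollary \ref{cor:descent}(1).
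It follows that multiplication by $c$ is an automorphism of $\uHom(N,E)$. Its
cofiber is $\uHom(N,E/c)$.
\end{proof}

\begin{ex}\label{ex:hodge}
The hypothesis on $c$ is necessary. Hodge cohomology relative to $S$ is
represented by a motivic spectrum $E$ with $\map(M(X),E)=R\Gamma(X,\cO)$. The
group of maps $N\to E$ is $t\,\cO(S)[t]$, and $c$ acts invertibly on it only if
$c$ is invertible on $S$. For this spectrum, Proposition \ref{prop:subdivision}
corresponds to the partial fraction expansion
\[
\frac1{1-y^c}=\frac1c\sum_{\zeta\in\mu}\frac1{1-\zeta y}.
\]
\end{ex}

Recall that the $\ell$-completion of a presentable stable $\infty$-category is
its quotient by the objects on which $\ell$ acts invertibly.

\begin{cor}\label{cor:complete}
If the prime $\ell$ is invertible on $S$, then
$\MS(S)^\wedge_\ell\simeq\SH(S)^\wedge_\ell$. If moreover no residue field of $S$
is $\F_2$, then $\PS(S)^\wedge_\ell\simeq\SH(S)^\wedge_\ell$.
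\end{cor}

\begin{proof}
The kernel of $L:\cC(S)\to\SH(S)$ is the localizing tensor ideal generated by
$N$. By Theorem \ref{thm:finite}, $\ell$ acts invertibly on all of its objects.
\end{proof}

An object $E$ of $\MS(S)$ defines a cohomology theory on all $S$-schemes
$f:X\to S$, smooth or not, by the formula $E(X)=\map(\one,f^*E)$.

\begin{cor}\label{cor:cdh}
Let $S$ be noetherian of finite dimension, let $c$ be invertible on $S$, and let
$E\in\MS(S)$. Then $X\mapsto E(X)/c$ is homotopy invariant and satisfies $cdh$
descent on $S$-schemes of finite type.
\end{cor}

\begin{proof}
By Theorem \ref{thm:finite} for $X$, the object $f^*(E/c)$ lies in $\SH(X)$.
Since $L$ is compatible with pullback, it is the pullback of $E/c$ in the sense
of $\SH$. The cohomology theory defined by an object of $\SH(S)$ is homotopy
invariant, and it satisfies $cdh$ descent by \cite[Proposition 3.7]{Ci}.
\end{proof}

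\section{The sphere spectrum and algebraic cobordism}\label{sec:main}

From now on we work in $\MS(S)$. As in \cite{AHI2}, an object is called
\emph{lisse} if it lies in the localizing subcategory generated by the dualizable
objects. We need the following known results.

\begin{thm}[Annala, Hoyois, Iwasa]\label{thm:AHI}
Let $S$ be a quasi-compact and quasi-separated scheme.
\begin{enumerate}
\item The objects $M(X)\otimes T^{n}$, with $X\in\Sm_S$ and $n\in\Z$, are compact
generators of $\MS(S)$ \cite{AI,AHI1}.
\item If $X$ is smooth and projective over $S$, then $M(X)$ is dualizable. The
spectrum $\MGL$ is lisse \cite{AHI2}.
\item There is a spectrum $\KGL\simeq\KGL\otimes T$, compatible with base change,
which represents nonconnective algebraic $K$-theory \cite{AI}.
\item There is a decomposition $\one_\Q\simeq\one_\Q^+\oplus\one_\Q^-$,
compatible with base change, in which $\one_\Q^+$ is a retract of $\KGL_\Q$. The
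summand $\one_\Q^-$ vanishes if $S$ is a $\Z[\zeta_n]$-scheme for some $n\ge3$
\cite{Ho}.
\end{enumerate}
\end{thm}

By (1), tensoring with $N$ preserves compact objects, so $\uHom(N,-)$ preserves
colimits. It also commutes with tensoring by a dualizable object. Therefore
\begin{equation}\label{eq:lisse}
\uHom(N,F)\otimes E\simeq\uHom(N,F\otimes E)
\qquad\text{for all $F$ and all lisse $E$.}
\end{equation}

\begin{lem}\label{lem:rational}
The spectrum $\one_\Q^-$ is homotopy invariant over every $S$. If $S$ is regular
and noetherian then $\one_\Q$ is homotopy invariant.
\end{lem}

\begin{proof}
For the first assertion, Lemma \ref{lem:local} lets us assume that $n=3$ or $n=4$
is invertible on $S$. Then $\one_\Q^-$ vanishes on $S_n$, and
Corollary \ref{cor:descent}(2) applies. If $S$ is regular and noetherian then so
is every $X\in\Sm_S$, and $K(X)\simeq K(X\times\A^1)$ by Quillen's theorem
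\cite{Qu1}. By parts (1) and (3) of Theorem \ref{thm:AHI}, $\KGL$ is homotopy
invariant. Hence so are $\KGL_\Q$ and its retract $\one_\Q^+$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{MainTheorem}
Let $S$ be a regular noetherian scheme, and let $\Lambda\subseteq\Q$ be the ring
obtained from $\Z$ by inverting the positive residue characteristics of $S$. Then
$E\otimes\Lambda$ is homotopy invariant for every lisse $E$ in $\MS(S)$. In
particular, if $S$ is a $\Q$-scheme then
\[
\one\xrightarrow{\ \simeq\ }L\one\qquad\text{and}\qquad
\MGL\xrightarrow{\ \simeq\ }L\MGL.
\]
\end{thm}

\begin{proof}
Put $G=\uHom(N,E\otimes\Lambda)$. A prime is either a residue characteristic of
$S$ or invertible on $S$. In the first case it acts invertibly on
$E\otimes\Lambda$, and in the second case it acts invertibly on $N$ by
Theorem \ref{thm:finite}. So every prime acts invertibly on $G$. Using
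\eqref{eq:lisse}, we get
\[
G\simeq G_\Q\simeq\uHom(N,\one_\Q\otimes E)\simeq\uHom(N,\one_\Q)\otimes E,
\]
which is zero by Lemma \ref{lem:rational}.
\end{proof}

\begin{cor}\label{cor:field}
Let $k$ be a field of characteristic~0.
\begin{enumerate}
\item An object of $\MS(k)$ is homotopy invariant if and only if it is lisse.
\item The endomorphism ring of $\one$ in $\MS(k)$ is the Grothendieck-Witt ring
$GW(k)$.
\item If $X$ is smooth and quasi-projective over $k$, the group of maps
$M(X)\to\MGL\otimes T^n$ in $\MS(k)$ is the Levine-Morel cobordism group
$\Omega^n(X)$.
\end{enumerate}
\end{cor}

\begin{proof}
Lisse objects lie in $\SH(k)$ by Theorem \ref{MainTheorem}. By resolution of
singularities, $\SH(k)$ is generated as a localizing subcategory by the objects
$L(M(Y)\otimes T^n)$ with $Y$ smooth and projective \cite{Ri}. The objects
$M(Y)\otimes T^n$ are dualizable, so $L$ does not change them. Since $\SH(k)$ is
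closed under colimits in $\MS(k)$, this proves (1). The groups in (2) and (3) can
now be computed in $\SH(k)$, where the answers are given by \cite{Mo} and by
\cite{Le,Ho15}.
\end{proof}

Finally we return to toric varieties. Let $k$ be a field of characteristic~0. For
$E\in\MS(k)$ and a $k$-scheme $X$, put $EH(X)=|E(X\times\Delta^\bullet)|$, where
$\Delta^\bullet$ is the algebraic cosimplicial simplex. For $E=\KGL$ this is
homotopy $K$-theory $KH(X)$. If $X$ is toric and $\fc=(c_1,c_2,\dots)$ is a
sequence of integers $\ge2$, a superscript $\fc$ denotes the colimit along the
dilations $\theta_{c_1},\theta_{c_2},\dots$ of $X$. The Dilation theorem
\cite[Theorem 7.5]{CHWW} asserts that
\begin{equation}\label{eq:CHWW}
K(X\times\Spec R)^\fc\simeq KH(X\times\Spec R)^\fc
\end{equation}
for every regular $k$-algebra $R$.

\begin{cor}\label{cor:toric}
Let $X$ be a toric variety over a field $k$ of characteristic~0, and let $\fc$ be
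a sequence of integers $\ge2$. Then
\[
E(X)^\fc\xrightarrow{\ \simeq\ }EH(X)^\fc
\]
for every lisse $E$ in $\MS(k)$, and in particular for $E=\one$ and $E=\MGL$.
\end{cor}

\begin{proof}
Let $F_E$ be the fiber of $E(-)\to EH(-)$, a presheaf on $k$-schemes. The functor
$E\mapsto F_E$ preserves colimits, and $F_E(Z)=0$ if the pullback of $E$ to $Z$
is homotopy invariant. By Theorem \ref{thm:finite} we have $F_E/c=0$ for all
$c\ge2$, so $F_E\simeq F_{E_\Q}$. Take $E=T^n$. By Lemma \ref{lem:rational} the
summand $T^n\otimes\one_\Q^-$ contributes nothing, so
Theorem \ref{thm:AHI} shows that the presheaf $F_{T^n}$ is a retract of
$F_{\KGL}$. By \eqref{eq:CHWW} and Zariski descent for $K$ and $KH$, it follows
that $F_{T^n}(X\times Y)^\fc=0$ for every smooth projective $Y$. Equivalently,
$F_E(X)^\fc=0$ for $E=M(Y)^\vee\otimes T^n$.

It remains to see that these $E$ generate the lisse objects. Dualizable objects
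are compact because $\one$ is. So by the proof of Corollary \ref{cor:field}, the
dualizable objects form the thick subcategory generated by the
$M(Y)\otimes T^n$. Applying duality, this thick subcategory is also generated by
the $M(Y)^\vee\otimes T^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHI1}
T.~Annala, M.~Hoyois and R.~Iwasa,
\emph{Algebraic cobordism and a Conner-Floyd isomorphism for algebraic
$K$-theory}, J. Amer. Math. Soc. 38 (2025), 243--289.

\bibitem{AHI2}
T.~Annala, M.~Hoyois and R.~Iwasa,
\emph{Atiyah duality for motivic spectra}, arXiv:2403.01561.

\bibitem{AI}
T.~Annala and R.~Iwasa,
\emph{Motivic spectra and universality of $K$-theory}, arXiv:2204.03434.

\bibitem{BCKS}
F.~Binda, J.~Cao, W.~Kai and R.~Sugiyama,
\emph{Torsion and divisibility for reciprocity sheaves and $0$-cycles with
modulus}, J. Algebra 469 (2017), 437--463.

\bibitem{Ci}
D.-C.~Cisinski,
\emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie},
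Ann. of Math. 177 (2013), 425--448.

\bibitem{CHWW}
G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker and C.~Weibel,
\emph{The $K$-theory of toric varieties in positive characteristic},
J. Topol. 7 (2014), 247--286; arXiv:1207.2891.

\bibitem{Gu}
J.~Gubeladze,
\emph{The nilpotence conjecture in $K$-theory of toric varieties},
Invent. Math. 160 (2005), 173--216.

\bibitem{Ho15}
M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology},
J. Reine Angew. Math. 702 (2015), 173--226.

\bibitem{Ho}
M.~Hoyois, \emph{Remarks on the motivic sphere without $\A^1$-invariance},
arXiv preprint, 2024.

\bibitem{vdK}
W.~van der Kallen, \emph{Descent for the $K$-theory of polynomial rings},
Math. Z. 191 (1986), 405--415.

\bibitem{Le}
M.~Levine, \emph{Comparison of cobordism theories},
J. Algebra 322 (2009), 3291--3317.

\bibitem{Mo}
F.~Morel, \emph{$\A^1$-algebraic topology over a field},
Lecture Notes in Math. 2052, Springer, 2012.

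\bibitem{MV}
F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes},
Publ. Math. IH\'ES 90 (1999), 45--143.

\bibitem{Qu1}
D.~Quillen, \emph{Higher algebraic $K$-theory. I},
Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{Qu2}
D.~Quillen, \emph{Projective modules over polynomial rings},
Invent. Math. 36 (1976), 167--171.

\bibitem{Ri}
J.~Riou, \emph{Dualit\'e de Spanier-Whitehead en g\'eom\'etrie alg\'ebrique},
C. R. Math. Acad. Sci. Paris 340 (2005), 431--436.

\bibitem{Ro}
M.~Robalo,
\emph{$K$-theory and the bridge from motives to noncommutative motives},
Adv. Math. 269 (2015), 399--550.

\bibitem{Ta}
G.~Tabuada,
\emph{$\A^1$-homotopy invariance of algebraic $K$-theory with coefficients and
du Val singularities}, Ann. K-Theory 2 (2017), 1--25.

\bibitem{Vo}
V.~Voevodsky, \emph{$\A^1$-homotopy theory},
Doc. Math., Extra Vol. ICM 1998, I, 579--604.

\bibitem{We}
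C.~Weibel, \emph{Mayer-Vietoris sequences and module structures on $NK_*$},
Lecture Notes in Math. 854, Springer, 1981, 466--493.

\end{thebibliography}

\end{document}
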